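\documentclass[12pt]{article}
\usepackage{a4wide,url,amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Out}{\mathcal{O}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\noisyR}{\mathrm{noisyR}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{Removing the Noise from Adaptive Sensing, and the Composition of Randomized Query Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adaptive sensing procedures are often built from an algorithm for noiseless data, by repeating each query until its answer is reliable. A sensor with adjustable precision can also spread a little precision over very many coordinates, and it is not clear that a noiseless algorithm can imitate this cheaply. In this work we show that every adaptive procedure taking noisy coordinate-wise measurements of a binary signal of length $n$ can be turned into a noiseless algorithm with exactly the same output distribution. If the procedure has expected total signal-to-noise ratio at most $\nu$, where $\nu\geq1$, and its output has entropy $H$, the algorithm makes $O(\nu\log n+\sqrt{\nu H})$ queries in expectation. This holds for every inference task and extends to every noise distribution. As a consequence we prove the composition conjecture for randomized query complexity up to a single logarithm: $R(f\circ g)=\Omega(R(f)R(g)/\log n)$ for all partial Boolean functions $f$ and $g$, where $n$ is the input length of $f$. Earlier general bounds allowed a polynomial loss, and a loss of $\sqrt{\log n/\log\log n}$ is known to be unavoidable.
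\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that an unknown signal can be probed one coordinate at a time, and that the experimenter decides, in view of the data so far, where to look next and how carefully. T\'anczos and Castro \cite{TC} proposed a general way of designing such experiments: start from an algorithm for the noiseless problem and replace each of its queries by a sequential test. They proved that this is nearly optimal for estimating several kinds of structured supports, with lower bounds tailored to each kind, and left arbitrary classes open. Behind their question lies a more basic one, which concerns neither a particular class nor a particular task. Can a procedure gain anything by taking many very weak measurements instead of a few reliable ones?

There is a reason to think so. A measurement with signal-to-noise ratio $\epsilon$ uses only $\epsilon$ of the budget, but the coordinate being measured moves the distribution of the result by about $\sqrt\epsilon$ in total variation. To imitate the measurement one must look at that coordinate with probability about $\sqrt\epsilon$. A unit budget spread over $n$ coordinates thus seems to be worth $\sqrt n$ noiseless queries, and for some tasks it is. In this paper we show that a large gain of this kind requires an output with large entropy. Otherwise each unit of budget can be replaced by $O(\log n)$ noiseless queries, however adaptively it is spent, and without changing the distribution of the output at all.

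The same question is the obstacle in a central problem of query complexity. Let $R$ denote bounded-error randomized query complexity. The composition conjecture asserts that $R(f\circ g)=\Omega(R(f)R(g))$, so that there is essentially no better way to compute $f\circ g$ than to run an algorithm for $f$ and evaluate $g$ whenever a bit is needed. The possible shortcut is to obtain cheap, weakly biased guesses for many copies of $g$. Ben-David and Blais \cite{BB} showed that this is the only shortcut, by proving $R(f\circ g)=\Omega(\noisyR(f)R(g))$, where $\noisyR(f)$ is the cost of computing $f$ from measurements of adjustable precision. They also disproved the conjecture for partial functions, with an example in which all complexities are polylogarithmic in the input length $n$ of $f$. To our knowledge it has remained open, even for total functions, whether the loss can be a power of $n$. We prove that it is at most $O(\log n)$.

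Sequential experimentation goes back to \cite{Wald,Chernoff}. The sensing model used here was developed in \cite{HCN,Castro}, and structured supports were treated in \cite{TC,CT}. Computation with noisy queries was studied in \cite{FRPU}. For non-adaptive measurements, strong data processing inequalities compare the information in noisy data with that in a random sample of noiseless entries \cite{PW}, but they do not provide a simulation of an adaptive procedure. As for composition, besides \cite{BB} there are the bound $\Omega(R(f)\sqrt{R(g)})$ \cite{GLSS}, bounds in which $R(g)$ or $R(f)$ is replaced by another measure \cite{BK,BDG,BBGM}, and the case $R(f)=\Theta(n)$ \cite{CKM}. Two ingredients of our proof have precedents. The switch in Section~\ref{sec:procedure} is a maximal coupling of two processes, as in \cite{Griffeath,MPR}, and the use of Pinsker's and the Cauchy--Schwarz inequalities to count corrections resembles protocol compression \cite{BBCR}. The new idea is to remove the measurements from last to first, and to charge the removals to the entropy of the \emph{simulation's own queries}. This bounds the number of queries in terms of its own square root.

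Section~\ref{sec:setting} gives the model and the main results. The conversion is described in Section~\ref{sec:procedure} and analyzed in Section~\ref{sec:upper}. Section~\ref{sec:lower} derives the lower bounds for sensing and for composed functions, and Section~\ref{sec:final} lists what remains open.

\section{Problem Setting}\label{sec:setting}

Let $n\geq2$ and write $[n]=\{1,\ldots,n\}$. The signal has entries $x_i=\mu\1_S(i)$, where $\mu>0$ is known and the support $S\subseteq[n]$ is not. As in \cite{TC}, a \emph{sensing procedure} observes
\[
Y_j=x_{A_j}+\Gamma_j^{-1/2}W_j\ ,\qquad j=1,2,\ldots\ ,
\]
where the $W_j$ are independent standard normal variables. The coordinate $A_j$ and the precision $\Gamma_j$ may depend on earlier observations and on internal randomness. The procedure eventually stops and returns an element of a finite set $\Out$. We write $\P_S$ and $\E_S$ for probability and expectation when the support is $S$. We allow $\Gamma_j=\infty$, and define the \emph{cost} of the procedure as
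\begin{equation}\label{eqn:cost}
\nu_S=\E_S\Big(\sum_j\min\{\mu^2\Gamma_j,1\}\Big)\ .
\end{equation}
The usual precision budget $\E_S(\sum_j\Gamma_j)\leq m$ implies $\nu_S\leq\mu^2m$. Let $H_S$ denote the entropy of the output under $\P_S$. All logarithms are natural.

A \emph{noiseless algorithm} is a randomized algorithm that adaptively queries the bits $\1_S(i)$ and returns an element of $\Out$. Only its queries are counted.

\subsection{Inference Goals}\label{sec:goals}

Our first goal is to reproduce the output of a sensing procedure, whatever that output is meant for.

\begin{theorem}\label{thm:sim}
For every sensing procedure $\A$ there is a noiseless algorithm $\B$ with the following property. For every $S\subseteq[n]$ under which $\A$ stops almost surely, the outputs of $\A$ and $\B$ have the same distribution, and the expected number of queries of $\B$ is at most
\[
32(\nu_S+1)\log n+4\sqrt{(\nu_S+1)H_S}\ .
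\]
\end{theorem}

To state the consequences, consider a class $\C$ of subsets of $[n]$ and a function $f:\C\to\Out$ whose value is to be found. Examples are testing a property of the support, detecting whether it is empty, and estimating it. Let $R(f)$ be the least $q$ such that some noiseless algorithm with at most $q$ queries returns $f(S)$ with probability at least $2/3$, for every $S\in\C$. Let $N(f)$ be the infimum of $\max_{S\in\C}\nu_S$ over the sensing procedures with the same guarantee.

When $\Out=\{0,1\}$ and sets are identified with binary strings, $f$ is a \emph{partial Boolean function} on $n$ bits. It is \emph{total} if $\C$ contains all sets. For another partial Boolean function $g$, the composition is
\[
(f\circ g)(z_1,\ldots,z_n)=f\big(g(z_1),\ldots,g(z_n)\big)\ ,
\]
on the inputs for which the right side is defined.

\begin{theorem}\label{thm:comp}
There is a universal constant $c>0$ such that, for every partial Boolean function $f$ on $n\geq2$ bits and every partial Boolean function $g$,
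\[
R(f\circ g)\geq c\ \frac{R(f)R(g)}{\log n}\ .
\]
\end{theorem}

Standard error reduction gives $R(f\circ g)=O(R(f)R(g)\log n)$. Hence $R(f\circ g)$ always equals $R(f)R(g)$ up to a factor $O(\log n)$ in either direction. Table~\ref{table} compares our bounds with the known examples, which are recalled in Section~\ref{sec:limits}.

\begin{table}[h]
\centering
\begin{tabular}{l|c|c}
& Always at most & Sometimes at least\\
\hline
queries needed to imitate a procedure & $\nu\log n+\sqrt{\nu H}$ & $\sqrt{\nu H}$\\
$R(f)/N(f)$ & $\log n$ & $\sqrt{\log n/\log\log n}$\\
$R(f)R(g)/R(f\circ g)$ & $\log n$ & $\sqrt{\log n/\log\log n}$
\end{tabular}
\caption{Orders of magnitude, for a procedure of cost $\nu\geq1$ and output entropy $H$. The middle column is proved here. The last column comes from examples in \cite{GLSS,BB}.}
\label{table}
\end{table}

\section{A General Noise Removal Procedure}\label{sec:procedure}

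The conversion is easiest to describe for general noise. A \emph{channel} is a pair of probability densities $(\varphi_0,\varphi_1)$ with respect to a common measure, written $\mathrm{d}y$. Measuring coordinate $i$ through the channel gives a fresh sample from $\varphi_b$, where $b=\1_S(i)$. The \emph{strength} of the channel is the squared Hellinger distance
\[
h^2=\int\big(\sqrt{\varphi_1}-\sqrt{\varphi_0}\big)^2\dd y\ .
\]
A Gaussian measurement of precision $\Gamma$ has strength $2-2e^{-\mu^2\Gamma/8}\leq\mu^2\Gamma/4$, and an exact one has strength $2$. In this section we convert a procedure that takes at most $T$ measurements, choosing the coordinate and the channel adaptively each time. The restriction to $T$ measurements is removed in Section~\ref{sec:gauss}.

\subsection{Noiseless-case algorithms}

An \emph{action} of a noiseless algorithm is either an output $o\in\Out$, which ends the run, or a query $(t,i)\in[T]\times[n]$, which is answered by $\1_S(i)$. The \emph{label} $t$ has no effect on the answer. It will tell us on behalf of which measurement the query was made. Our algorithms use each label at most once in a run, although they may query a coordinate repeatedly.

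A \emph{history} is a sequence of actions, together with the answers to the queries among them. An algorithm specifies a distribution for the next action after each unfinished history. The \emph{weight} $w(z)$ of a history $z$ is the product of the probabilities of the actions in it. Write $za$ for the history $z$ extended by the action $a$ and, if $a$ is a query, by its answer. The weight $w(za)$ does not depend on this last answer, and
\begin{equation}\label{eqn:weights}
w(\emptyset)=1\ ,\qquad w(z)=\sum_aw(za)\quad\text{for every unfinished $z$}\ .
\end{equation}
Conversely, any nonnegative weights with these properties define an algorithm. The weights do not depend on $S$. If the answers in $z$ agree with $S$, then $w(z)$ is the probability of reaching $z$ under $S$.

The final history of a run is called its \emph{record}. A \emph{mixture} of algorithms is the algorithm obtained by averaging their weights. Under every $S$, the law of its record is the corresponding mixture of laws.

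\subsection{From the noisy to the noiseless case}

Suppose that we have two algorithms $\B^0$ and $\B^1$, using only labels larger than $t$, and that we wish to run $\B^b$ for $b=\1_S(i)$. Querying $i$ at the outset is wasteful if the two algorithms behave alike. Algorithm~\ref{algo} follows the behavior they have in common, and queries $i$ only when this runs out.

\begin{algorithm}[h]
\caption{$\mathrm{Switch}_{t,i}(\B^0,\B^1)$}\label{algo}
\KwIn{the weights $w^0,w^1$ of $\B^0,\B^1$; put $u=\min\{w^0,w^1\}$}
Start with $z=\emptyset$ and with $b$ unknown\;
\While{$z$ is unfinished}{
\If{$b$ is unknown}{
Select each action $a$ with probability $u(za)/u(z)$\;
With the remaining probability, query $(t,i)$ and let $b$ be the answer\;
}
\If{$b$ is now known}{
Select $a$ with probability proportional to $w^b(za)-u(za)$\;
}
Perform $a$ and replace $z$ by $za$\;
}
\end{algorithm}

The additional query $(t,i)$ is part of the record of the switch, but it is not appended to $z$. By \eqref{eqn:weights} we have $\sum_au(za)\leq u(z)$, so the remaining probability is nonnegative. If a normalizing constant vanishes, the switch stops with some fixed output. The proof of Lemma~\ref{lem:switch} shows that this happens with probability zero.

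Now take a procedure $\A$ with at most $T$ measurements and fix its internal randomness. A \emph{node} $v$ is a list of the results of its first $t-1$ measurements, and $vy$ is that list extended by the result $y$. We define a noiseless algorithm $\B_v$, with labels at least $t$, by backward induction on $t$. If $\A$ stops at $v$, then $\B_v$ returns the same output and makes no query. If $\A$ measures coordinate $i$ through $(\varphi_0,\varphi_1)$ at $v$, we form two mixtures and switch between them:
\begin{equation}\label{eqn:recursion}
\B_v^b=\int\B_{vy}\,\varphi_b(y)\dd y\quad(b=0,1)\ ,\qquad
\B_v=\mathrm{Switch}_{t,i}(\B_v^0,\B_v^1)\ .
\end{equation}
There are finitely many histories, and their weights are given by explicit formulas, so they depend measurably on $v$ and on the internal randomness. Finally, $\B$ is the mixture of the algorithms at the root over the internal randomness of $\A$.

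Note that $\B$ never generates the noisy measurements. It only reproduces their effect on what happens later, and this includes their effect on its own later queries.

\section{Performance Upper Bounds}\label{sec:upper}

We first determine the price of one switch, and then add up the prices along a run. Throughout, $\TV$ is the total variation distance, $D(\cdot\|\cdot)$ is the Kullback--Leibler divergence, and $\Ent$ is the entropy of a distribution.

\subsection{Analysis of the switch}

\begin{lemma}\label{lem:switch}
Fix $S$, let $b=\1_S(i)$, and let $q^0,q^1$ be the laws under $S$ of the records of $\B^0,\B^1$. The record of $\mathrm{Switch}_{t,i}(\B^0,\B^1)$, after deleting the query with label $t$ if there is one, has law $q^b$. That query is made with probability $\TV(q^0,q^1)$.
\end{lemma}

\begin{proof}
We claim that each history $z$ that agrees with $S$ is reached with $b$ unknown with probability $u(z)$, and with $b$ known with probability $w^b(z)-u(z)$. This holds for $z=\emptyset$. Suppose that it holds for an unfinished $z$. Then $za$ is reached with $b$ unknown with probability $u(za)$, and the additional query is made at $z$ with probability $u(z)-\sum_au(za)$. Hence the probability of being at $z$ and knowing $b$ when the action is selected is
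\[
w^b(z)-u(z)+u(z)-\sum_au(za)=\sum_a\big(w^b(za)-u(za)\big)\ ,
\]
by \eqref{eqn:weights}. This is the normalizing constant used by the switch, so $za$ is reached with $b$ known with probability $w^b(za)-u(za)$. The claim follows by induction.

A finished $z$ that agrees with $S$ is therefore reached with total probability $w^b(z)=q^b(z)$. Summing over such $z$, the additional query has probability $1-\sum_z\min\{q^0(z),q^1(z)\}=\TV(q^0,q^1)$.
\end{proof}

In \eqref{eqn:recursion} the two algorithms are mixtures of the same components. They can only be far apart if the channel is strong, or if the record reveals much about the component that was used.

\begin{lemma}\label{lem:info}
Let $(\varphi_0,\varphi_1)$ be a channel of strength $h^2$ and let $(q_y)$ be a measurable family of distributions on a finite set. Put $q^0=\int q_y\varphi_0(y)\dd y$ and $q^1=\int q_y\varphi_1(y)\dd y$. For either $b\in\{0,1\}$,
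\[
\TV(q^0,q^1)\leq h^2+h\sqrt{2I}\ ,\qquad\text{where}\quad I=\Ent(q^b)-\int\Ent(q_y)\varphi_b(y)\dd y\ .
\]
\end{lemma}

\begin{proof}
Let $\delta(y)=\TV(q_y,q^b)\leq1$. Since $I=\int D(q_y\|q^b)\varphi_b(y)\dd y$, Pinsker's inequality gives $\int\delta^2\varphi_b\dd y\leq I/2$. Let $\gamma=|\sqrt{\varphi_1}-\sqrt{\varphi_0}|$, so that $\int\gamma^2\dd y=h^2$ and $|\varphi_1-\varphi_0|\leq\gamma^2+2\gamma\sqrt{\varphi_b}$. As $\varphi_1-\varphi_0$ integrates to zero,
\[
q^1-q^0=\int(q_y-q^b)\big(\varphi_1(y)-\varphi_0(y)\big)\dd y\ .
\]
By the triangle and Cauchy--Schwarz inequalities,
\[
\TV(q^0,q^1)\leq\int\big(\gamma^2+2\gamma\sqrt{\varphi_b}\big)\delta\dd y\leq h^2+2h\sqrt{I/2}\ .\qedhere
\]
\end{proof}

\subsection{General analysis of the conversion}

\begin{proposition}\label{prop:core}
Let $\A$ take at most $T$ measurements, and let $\B$ be defined by \eqref{eqn:recursion}. Fix any $S$. Let $\kappa$ be the expected total strength of the measurements of $\A$, and let $H$ be the entropy of its output, both under $\P_S$. Then the outputs of $\A$ and $\B$ have the same distribution, and the expected number $Q$ of queries of $\B$ satisfies
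\[
Q\leq2\kappa\big(1+\log(2nT)\big)+\sqrt{8\kappa(H+\log2)}\ .
\]
\end{proposition}

\begin{proof}
All laws below are taken under $S$. Fix the internal randomness of $\A$. For a node $v$, let $q_v$ be the law of the record of $\B_v$, and let $Q_v$ be its expected number of queries. If $\A$ stops at $v$ then $Q_v=\Ent(q_v)=0$.

Suppose that $\A$ measures coordinate $i$ at $v$, through a channel $(\varphi_0,\varphi_1)$ of strength $h_v^2$, and that this is its measurement number $t$. Let $b=\1_S(i)$, so that the result has density $\varphi_b$. By Lemma~\ref{lem:switch}, deleting the query with label $t$ turns the record of $\B_v$ into a record with law
\[
q_v^b=\int q_{vy}\,\varphi_b(y)\dd y\ .
\]
The deletion does not affect the output. By backward induction, the output of $\B_v$ is thus distributed as that of $\A$ started at $v$. This proves the first assertion.

Let $I_v=\Ent(q_v^b)-\int\Ent(q_{vy})\varphi_b(y)\dd y$. Lemmas~\ref{lem:switch} and~\ref{lem:info} give
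\begin{equation}\label{eqn:Qstep}
Q_v\leq\int Q_{vy}\,\varphi_b(y)\dd y+h_v^2+h_v\sqrt{2I_v}\ .
\end{equation}
The deletion is a deterministic function of the record, because no other query carries the label $t$. A function cannot increase entropy, so
\begin{equation}\label{eqn:Estep}
\Ent(q_v)\geq\Ent(q_v^b)=\int\Ent(q_{vy})\,\varphi_b(y)\dd y+I_v\ .
\end{equation}

Iterate \eqref{eqn:Qstep} and \eqref{eqn:Estep} from the root, and average over the internal randomness. Let $E$ be the entropy of the record of $\B$. By concavity it is at least the average entropy at the root. We obtain
\[
Q\leq\E_S\sum_v\big(h_v^2+h_v\sqrt{2I_v}\big)\qquad\text{and}\qquad\E_S\sum_vI_v\leq E\ ,
\]
where the sums are over the nodes at which $\A$ takes a measurement during its run. The Cauchy--Schwarz inequality now yields
\begin{equation}\label{eqn:QE}
Q\leq\kappa+\sqrt{2\kappa E}\ .
\end{equation}

It remains to bound $E$. Since $S$ is fixed, the record is determined by the output and the list of labelled queries. Assigning mass $2^{-\ell-1}(nT)^{-\ell}$ to each list of length $\ell\geq0$ defines a probability distribution on lists. The entropy of the list is at most its cross entropy with this distribution. Therefore, with $L=\log(2nT)$,
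\begin{equation}\label{eqn:EQ}
E\leq H+\log2+LQ\ .
\end{equation}
Combining \eqref{eqn:QE} and \eqref{eqn:EQ}, and using $\sqrt{2\kappa LQ}\leq\kappa L+Q/2$, we get
\[
Q\leq\kappa+\sqrt{2\kappa(H+\log2)}+\kappa L+Q/2\ .
\]
Since $Q\leq T$ is finite, we may subtract $Q/2$ from both sides.
\end{proof}

\subsubsection{Gaussian noise}\label{sec:gauss}

A sensing procedure may take an unbounded number of measurements of tiny precision. To remove the dependence on $T$ we acquire the data in blocks.

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Write $\bar\nu=\nu_S+1$, and split $\nu_S=\nu'+\nu''$, where $\nu'$ comes from the measurements with $\mu^2\Gamma_j<1$ and $\nu''$ is the expected number of the others. Each of the latter can be produced by one exact measurement, to which we add noise ourselves.

For the former, let $X_i$, $i\in[n]$, be independent standard Brownian motions with drifts $x_i$. A measurement of coordinate $i$ with precision $\Gamma$ can be realized as $\Gamma^{-1}$ times the increment of $X_i$ over the next unused time interval of length $\Gamma$. Divide time into blocks of length $\Gamma_0=1/(n\mu^2)$. The path of $X_i$ over a block is determined by its increment, which is equivalent to one measurement of precision $\Gamma_0$, and by an independent Brownian bridge, whose law does not involve $x_i$. We generate each block in this way when it is first needed. If the total time used on coordinate $i$ is $U_i$, at most $U_i/\Gamma_0+1$ blocks are needed there.

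The new procedure has the same output distribution as $\A$. It uses at most $n\nu'+n$ blocks in expectation, each of strength at most $1/(4n)$, and $\nu''$ exact measurements in expectation. Its number of measurements $J$ and its expected total strength $\kappa$ therefore satisfy
\begin{equation}\label{eqn:blocks}
\E_SJ\leq n\bar\nu\ ,\qquad\kappa\leq2\bar\nu\ .
\end{equation}

Put $T=n^2$, and stop with a special output $\star$ if more than $T$ measurements are requested. We also assign the output $\star$ to a run that continues forever without requesting a measurement, which is a null event under the supports considered. By Markov's inequality, $\star$ has probability at most $\bar\nu/n$. The truncated output is a function of the original output and of one further bit, so its entropy is at most $H_S+\log2$.

Apply Proposition~\ref{prop:core} to the truncated procedure. If the resulting algorithm returns $\star$, query all $n$ coordinates. Then $S$ is known, and we draw the output from the law under $\P_S$ of the untruncated output conditioned on $J>T$. The final output has exactly the required distribution, and the construction does not depend on $S$. The expected number of queries is at most
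\[
4\bar\nu\big(1+\log(2n^3)\big)+4\sqrt{\bar\nu(H_S+2\log2)}+\bar\nu
\ \leq\ 16\bar\nu\log n+10\bar\nu+4\sqrt{\bar\nu H_S}\ .
\]
Since $10\leq16\log n$ for $n\geq2$, the theorem follows.
\end{proof}

\subsubsection{Other noise distributions}

The shape of the noise only entered through \eqref{eqn:blocks}, and this gives the following.

\begin{corollary}[arbitrary noise]\label{cor:noise}
Suppose that all measurements are made through a fixed channel of strength $h^2>0$. Then Theorem~\ref{thm:sim} holds with $\nu_S$ defined as $h^2$ times the expected number of measurements.
\end{corollary}

\begin{proof}
If $h^2\geq1/n$, then \eqref{eqn:blocks} already holds. Otherwise, acquire the samples of each coordinate in blocks of size $k=\lceil1/(nh^2)\rceil$, so that $1/n\leq kh^2\leq2/n$. A block is one measurement through a channel of strength at most $kh^2$, as squared Hellinger distance is subadditive over products. The expected number of blocks is at most $\nu_S/(kh^2)+n\leq n(\nu_S+1)$, and their expected total strength is at most $\nu_S+2$. Thus \eqref{eqn:blocks} holds again, and the rest of the proof is unchanged.
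\end{proof}

\section{Lower Bounds}\label{sec:lower}

Theorem~\ref{thm:sim} transfers lower bounds from noiseless algorithms to noisy ones. We apply it first to sensing and then to composed functions. We close with the examples that limit any further improvement.

\subsection{Adaptive Sensing}

When the task has a single correct answer, the entropy term can be eliminated, however many answers are possible.

\begin{proposition}\label{prop:RN}
There is a universal constant $C$ such that $R(f)\leq C\,N(f)\log n$ for every class $\C$ and every $f:\C\to\Out$.
\end{proposition}

\begin{proof}
We may assume that $f$ is not constant. Take a procedure with error probability at most $1/3$ and cost at most $\nu$ on $\C$. Necessarily $\nu\geq1/9$, by Lemma~\ref{lem:constant} in the Appendix.

Run the procedure twice, independently. Return the common output if the two runs agree, and a symbol $\bot$ otherwise. If the original output has distribution $\pi$, the new one has entropy at most
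\[
\frac1e+\sum_o\pi_o^2\log\frac1{\pi_o^2}\leq\frac1e+\frac2e\sum_o\pi_o\leq2\ ,
\]
because $-p\log p\leq1/e$. The new output equals $f(S)$ with probability at least $4/9$, and is a wrong element of $\Out$ with probability at most $1/9$. By Theorem~\ref{thm:sim} a noiseless algorithm has the same guarantees, and makes in expectation at most
\[
Q=32(2\nu+1)\log n+4\sqrt{2(2\nu+1)}=O(\nu\log n)
\]
queries. Repeat this algorithm up to six times, returning the first output other than $\bot$, and give up rather than exceed $60Q$ queries in total. The error probability is at most $1/5+(5/9)^6+1/10<1/3$. Hence $R(f)\leq60Q$.
\end{proof}

\begin{corollary}[any task]\label{cor:budget}
Let $f$ be non-constant, and let $m^*(f)$ be the infimum of the precision budgets with which $f$ can be found with error probability at most $1/3$. For universal constants $c,C>0$,
\[
c\,\frac{R(f)}{\log n}\leq\mu^2m^*(f)\leq C\,R(f)\log\big(2R(f)\big)\ .
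\]
\end{corollary}

\begin{proof}
The lower bound follows from Proposition~\ref{prop:RN} and $N(f)\leq\mu^2m^*(f)$. The upper bound is the conversion used in \cite{TC}. Take a noiseless algorithm with $q=O(R(f))$ queries and error probability at most $1/6$. Answer each query by comparing a measurement of precision $8\mu^{-2}\log(6q)$ with $\mu/2$. Each answer is wrong with probability at most $1/(6q)$.
\end{proof}

\begin{remark}
Since Theorem~\ref{thm:sim} preserves the output distribution, it applies to every loss function. For the criterion $\E_S|\hat S\triangle S|\leq\varepsilon\leq1$ of \cite{TC}, subadditivity of entropy over the coordinates gives $H_S\leq\log(en)$. A precision budget $m$ can then be replaced by $O((\mu^2m+1)\log n)$ expected queries, with the same $\varepsilon$.
\end{remark}

\subsection{Composed Functions}

In the model of \cite{BB}, an algorithm adaptively chooses a coordinate and a bias $\beta\in[-1,1]$, pays $\beta^2$, and receives a fresh random bit that equals the chosen input bit with probability $(1+\beta)/2$. The quantity $\noisyR(f)$ is the infimum of the worst-case expected total payment, over the algorithms that compute $f$ with error probability at most $1/3$. We use the following result of Ben-David and Blais.

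\begin{lemma}[\cite{BB}]\label{lem:BB}
There is a universal constant $c>0$ such that, for all partial Boolean functions $f$ and $g$,
\[
R(f\circ g)\geq c\,\noisyR(f)\,R(g)\ .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
We show that $N(f)\leq8\,\noisyR(f)$. It is enough to consider $\beta>0$, since an answer can be negated and an unbiased bit is free. If $\beta>1/2$, we produce the answer from an exact measurement, which costs $1\leq4\beta^2$ according to \eqref{eqn:cost}. If $\beta\leq1/2$, we compare a measurement with $\mu/2$, choosing its precision so that
\[
\mu\sqrt\Gamma/2=\Phi^{-1}\big((1+\beta)/2\big)\ ,
\]
where $\Phi$ is the standard normal distribution function. By convexity the right side is at most $2\beta\,\Phi^{-1}(3/4)\leq1.4\beta$, so $\mu^2\Gamma\leq8\beta^2$. Proposition~\ref{prop:RN} now gives
\[
\noisyR(f)\geq\frac{R(f)}{8C\log n}\ ,
\]
and Lemma~\ref{lem:BB} completes the proof.
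\end{proof}

Let $f^1=f$ and $f^k=f\circ f^{k-1}$. In this recursion the outer function always has $n$ input bits, so induction on $k$ gives the following.

\begin{corollary}[iterated composition]
For a universal constant $c>0$, every partial Boolean function $f$ on $n\geq2$ bits satisfies $R(f^k)\geq(cR(f)/\log n)^k$ for all $k\geq1$.
\end{corollary}

\subsection{Limits of Noise Removal}\label{sec:limits}

The next two examples are adapted from \cite{GLSS} and \cite{BB}, respectively. They are verified in the Appendix.

\begin{proposition}\label{prop:limits}
\begin{enumerate}
\item[(i)] For every $1\leq\nu\leq n$ there is a procedure with $\nu_S=\nu$ and $H_S\leq n$ for all $S$, such that any noiseless algorithm with the same output distributions makes at least $\sqrt{\nu n}/3$ queries in expectation, for some $S$.
\item[(ii)] For infinitely many $n$ there is a partial Boolean function $f$ on $n$ bits with $R(f)=\Omega(\sqrt{\log n\log\log n})$, while $N(f)$ and $\noisyR(f)$ are $O(\log\log n)$.
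\end{enumerate}
\end{proposition}

By (i), Theorem~\ref{thm:sim} is optimal up to a constant factor in that example whenever $\nu\leq n/\log^2n$. By (ii), the logarithm in Proposition~\ref{prop:RN} cannot be replaced by anything of smaller order than $\sqrt{\log n/\log\log n}$. The same holds for Theorem~\ref{thm:comp}, because Lemma~\ref{lem:BB} is tight when $g$ is the gap majority function on $n$ bits \cite{BB}.

\section{Final Remarks}\label{sec:final}

We have shown that weak measurements can be removed from any adaptive procedure, at a logarithmic price unless the output has large entropy, and that randomized query complexity is therefore multiplicative under composition up to a logarithm. The logarithm has a concrete source. The location of a query carries about $\log n$ bits, so it can depend on many weak measurements at once.

Our results do not settle three questions. First, the worst possible loss lies between $\sqrt{\log n/\log\log n}$ and $\log n$, and we have not determined its order. Second, for total functions no loss may be needed at all. Theorem~\ref{thm:comp} does not decide this, and it is informative only when $R(f)$ is of larger order than $\log n$. Third, the algorithm of Section~\ref{sec:procedure} is economical in queries only, and we do not know whether it can be made computationally efficient.

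\appendix
\section*{Appendix}

\begin{lemma}\label{lem:constant}
If $f$ is not constant, then $N(f)\geq1/9$.
\end{lemma}

\begin{proof}
Take $S,S'\in\C$ with $f(S)\neq f(S')$, and a procedure with error probability at most $1/3$. Abort it just before its first measurement with $\mu^2\Gamma_j\geq1$. Under $S$ this happens with probability at most $\nu_S$. The aborted procedure thus returns $f(S)$ with probability at least $2/3-\nu_S$ under $S$, and at most $1/3$ under $S'$. By the chain rule, the divergence of its data under $S$ from its data under $S'$ is at most $\nu_S/2$. Pinsker's inequality gives $1/3-\nu_S\leq\sqrt{\nu_S}/2$, which forces $\nu_S\geq1/9$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limits}]
Comparing a measurement of precision $\Gamma\leq\mu^{-2}$ with $\mu/2$ gives the correct bit with probability $\Phi(\mu\sqrt\Gamma/2)$, and
\begin{equation}\label{eqn:bias}
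\frac12+\frac{\mu\sqrt\Gamma}6\leq\Phi\Big(\frac{\mu\sqrt\Gamma}2\Big)\leq\frac12+\frac{\mu\sqrt\Gamma}2\ .
\end{equation}

(i) Measure each coordinate once with $\mu^2\Gamma=\nu/n$, and return the $n$ guessed bits. By \eqref{eqn:bias}, the expected number of correct bits is at least $n/2+\sqrt{\nu n}/6$. Now let $S$ be uniformly random. A noiseless algorithm guesses each coordinate that it has not queried correctly with probability $1/2$. With $Q$ queries in expectation it therefore gets at most $n/2+Q/2$ bits right in expectation, and so $Q\geq\sqrt{\nu n}/3$.

(ii) Let $k$ be large, $n=k+2^k$ and $\theta=4\sqrt{k\log k}$. The first $k$ input bits encode an address $a\in\{\pm1\}^k$. The others are cells indexed by $y\in\{\pm1\}^k$. We are promised that for some bit $\sigma$, which is the value of $f$, each cell $y$ contains $\sigma\cdot\1\{\langle y,a\rangle\geq\theta\}$.

Guess each address bit from one measurement with $\mu^2\Gamma=36\theta^2/k^2\leq1$. Then read the cell indexed by the vector $y$ of guesses, and return its content. By \eqref{eqn:bias} we have $\E\langle y,a\rangle\geq2\theta$, so Hoeffding's inequality bounds the error probability by $e^{-\theta^2/(2k)}=k^{-8}$. The cost is $O(\log k)$. By the upper bound in \eqref{eqn:bias}, the payment in the model of \cite{BB} is $O(\log k)$ as well.

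Now consider a noiseless algorithm with at most $\theta/2$ queries. Run it with $\sigma=0$ and a uniformly random address. When it queries a cell $y$, the address bits seen so far contribute at most $\theta/2$ to $\langle y,a\rangle$, and the others are conditionally independent and uniform. Hence $\langle y,a\rangle\geq\theta$ has conditional probability at most $e^{-\theta^2/(8k)}=k^{-2}$. With probability at least $1-1/k$ no such cell is queried, and then the run is the same for $\sigma=1$. The algorithm cannot have error probability at most $1/3$ in both cases, and so $R(f)>\theta/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBCR} B.~Barak, M.~Braverman, X.~Chen and A.~Rao. How to compress interactive communication. \emph{SIAM Journal on Computing}, 42(3), 2013.

\bibitem{BDG} A.~Bassilakis, A.~Drucker, M.~G\"o\"os, L.~Hu, W.~Ma and L.-Y.~Tan. The power of many samples in query complexity. In \emph{ICALP}, 2020.

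\bibitem{BB} S.~Ben-David and E.~Blais. A tight composition theorem for the randomized query complexity of partial functions. In \emph{FOCS}, 2020. arXiv:2002.10809.

\bibitem{BBGM} S.~Ben-David, E.~Blais, M.~G\"o\"os and G.~Maystre. Randomised composition and small-bias minimax. In \emph{FOCS}, 2022.

\bibitem{BK} S.~Ben-David and R.~Kothari. Randomized query complexity of sabotaged and composed functions. \emph{Theory of Computing}, 14, 2018.

\bibitem{Castro} R.~M.~Castro. Adaptive sensing performance lower bounds for sparse signal detection and support estimation. \emph{Bernoulli}, 20(4), 2014.

\bibitem{CT} R.~M.~Castro and E.~T\'anczos. Adaptive compressed sensing for support recovery of structured sparse sets. \emph{IEEE Transactions on Information Theory}, 63(3), 2017. arXiv:1410.4593.

\bibitem{CKM} S.~Chakraborty, C.~Kayal, R.~Mittal, M.~Paraashar, S.~Sanyal and N.~Saurabh. On the composition of randomized query complexity and approximate degree. In \emph{APPROX/RANDOM}, 2023.

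\bibitem{Chernoff} H.~Chernoff. Sequential design of experiments. \emph{Annals of Mathematical Statistics}, 30(3), 1959.

\bibitem{FRPU} U.~Feige, P.~Raghavan, D.~Peleg and E.~Upfal. Computing with noisy information. \emph{SIAM Journal on Computing}, 23(5), 1994.

\bibitem{GLSS} D.~Gavinsky, T.~Lee, M.~Santha and S.~Sanyal. A composition theorem for randomized query complexity via max-conflict complexity. In \emph{ICALP}, 2019.

\bibitem{Griffeath} D.~Griffeath. A maximal coupling for Markov chains. \emph{Zeitschrift f\"ur Wahrscheinlichkeitstheorie und verwandte Gebiete}, 31, 1975.

\bibitem{HCN} J.~Haupt, R.~M.~Castro and R.~Nowak. Distilled sensing: adaptive sampling for sparse detection and estimation. \emph{IEEE Transactions on Information Theory}, 57(9), 2011.

\bibitem{MPR} U.~Maurer, K.~Pietrzak and R.~Renner. Indistinguishability amplification. In \emph{CRYPTO}, 2007.

\bibitem{PW} Y.~Polyanskiy and Y.~Wu. Strong data-processing inequalities for channels and Bayesian networks. In \emph{Convexity and Concentration}, Springer, 2017.

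\bibitem{TC} E.~T\'anczos and R.~M.~Castro. Adaptive sensing for estimation of structured sparse signals. \emph{IEEE Transactions on Information Theory}, 61(4), 2015.

\bibitem{Wald} A.~Wald. Sequential tests of statistical hypotheses. \emph{Annals of Mathematical Statistics}, 16(2), 1945.

\end{thebibliography}

\end{document}
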